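\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=2.5cm,right=2.5cm]{geometry}

\def\E{\mathbb E}
\def\p{\mathbb P}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cJ{\mathcal{J}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dcx}{d_{\rm cx}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dc}{dc}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}

\title[Convex concentration and Gaussian smoothing]{Convex concentration, Gaussian smoothing and Hanson-Wright inequalities of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

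\begin{document}

\begin{abstract}
Let $X$ be a random vector in $\R^n$ whose convex Lipschitz functions have sub-Gaussian concentration with constant $K$. We prove that after adding independent Gaussian noise of standard deviation $n^{o(1)}K$ it satisfies the Gaussian isoperimetric inequality, and hence the logarithmic Sobolev inequality. Consequently, polynomials of any fixed degree in $X$ itself obey Lata{\l}a's estimates for Gaussian chaos, with constant $n^{o(1)}K$. Under this assumption such estimates were known only for quadratic polynomials, by the work of Vu-Wang and Adamczak.

We also show that the dependence on the dimension cannot be removed, already for cubic polynomials, and that convex concentration does not imply the uniform Hanson-Wright inequality. The latter result answers a question of Adamczak.
\end{abstract}

\maketitle

\section{Introduction}

A mean zero random vector $X$ in $\R^n$ satisfies the Hanson-Wright inequality with constant $K$ if for all matrices $A$ and all $t>0$,
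\begin{equation}\label{eq:HW}
\p(|X^TAX-\E X^TAX|\ge t)\le 2\exp\Big(-\min\Big(\frac{t^2}{K^4\|A\|_{HS}^2},\frac{t}{K^2\|A\|}\Big)\Big).
\end{equation}
For independent sub-Gaussian coordinates estimates of this kind go back to \cite{HW}. Their counterpart in higher degree was found by Lata{\l}a \cite{La}, who determined, up to constants, all moments of Gaussian chaoses. Adamczak and Wolff \cite{AW} extended his upper bound to arbitrary polynomials in vectors which either have independent sub-Gaussian coordinates or satisfy the logarithmic Sobolev inequality.

Many dependent vectors of interest are discrete and satisfy neither assumption. What one often knows about them is that \emph{convex} Lipschitz functions are concentrated. Vu and Wang \cite{VW} showed that this implies \eqref{eq:HW} up to logarithmic factors. Adamczak \cite{Ad} removed these factors and asked whether the same assumption gives a uniform version of \eqref{eq:HW}, for suprema of quadratic forms. Both proofs start by writing a quadratic form as a difference of two convex ones of the same size. In higher degree, a reduction to convex functions was carried out by Meckes and Szarek \cite{MS} for traces of polynomials in random matrices. Estimates for general polynomials are available in particular models, e.g.\ for the Ising model \cite{GSS,AKPS} and for conditioned Bernoulli variables \cite{AP}, but they rest on functional inequalities proved for the model at hand. To our knowledge, convex concentration alone was not known to give bounds close to the Gaussian ones even for cubic polynomials.

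We prove that it does so in every degree, up to a factor $n^{o(1)}$ (Theorem \ref{thm:poly}). This follows from a structural result (Theorem \ref{thm:main}): Gaussian noise only $n^{o(1)}$ times larger than the convex concentration constant turns convex concentration into the Gaussian isoperimetric inequality. We then show (Theorem \ref{thm:counter}) that some dependence on $n$ is unavoidable from degree three on, and that the answer to Adamczak's question is negative.

\medskip

The results are stated and discussed in Section \ref{sec:main}. Section \ref{sec:proofs} contains the proofs of the two positive results, and Section \ref{sec:counter} the counterexamples.

\section{Main results}\label{sec:main}

We write $|\cdot|$ for the Euclidean norm of a vector and for the Hilbert-Schmidt norm of a matrix or a tensor. The letter $G$ denotes a standard Gaussian vector, independent of the other variables. We use the terminology of \cite{Ad}.

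\begin{defi}
A random vector $X$ in $\R^n$ has the concentration property with constant $K$ if all $1$-Lipschitz functions $\varphi\colon\R^n\to\R$ satisfy $\E|\varphi(X)|<\infty$ and
\[
\p(|\varphi(X)-\E\varphi(X)|\ge t)\le 2\exp(-t^2/K^2),\qquad t>0.
\]
It has the convex concentration property with constant $K$ if this holds for all convex $1$-Lipschitz functions.
\end{defi}

Let $\Phi$ be the standard normal distribution function and let $\mathcal I=\Phi'\circ\Phi^{-1}$. For a measure $\nu$ set $\nu^+(A)=\liminf_{r\to0^+}(\nu(A_r)-\nu(A))/r$, where $A_r$ is the $r$-neighbourhood of $A$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. If a random vector $X$ in $\R^n$ has the convex concentration property with constant $K$ and $\sigma\ge C_\varepsilon n^\varepsilon K$, then the law $\nu$ of $X+\sigma G$ satisfies
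\begin{equation}\label{eq:iso}
\nu^+(A)\ge \frac{1}{C\sigma}\,\mathcal I(\nu(A))
\end{equation}
for all Borel sets $A$. In particular $\Ent_\nu f^2\le C\sigma^2\int|\nabla f|^2d\nu$ for all bounded Lipschitz $f$, and $X+\sigma G$ has the concentration property with constant $C\sigma$. Here $C$ is a universal constant.
\end{theorem}

\paragraph{\bf Remarks}

\paragraph{1.} The assumption holds with a dimension-free $K$ for vectors with independent bounded coordinates \cite{Ta}, for bounded uniformly mixing sequences \cite{Sa}, under Dobrushin type conditions and for sampling without replacement \cite{Pa}. We do not assume any functional inequality, nor that the convex concentration of $X$ tensorizes.

\paragraph{2.} Logarithmic Sobolev inequalities for Gaussian convolutions were studied in \cite{Zi,BGMZ,CCN}. For $X$ in a ball of radius $R$ the results of \cite{BGMZ,CCN} give a constant of order $\sigma^2$ once $\sigma$ is at least of order $R$. In the above examples this requires $\sigma$ of order $\sqrt n$.

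\paragraph{3.} It is not enough to assume that $X$ is sub-Gaussian. If $X$ equals $0$ or a standard Gaussian vector, each with probability $1/2$, then $|X+\sigma G|$ fluctuates by about $\sqrt n/\sigma$ for $\sigma\ge1$. Thus \eqref{eq:iso} forces $\sigma\ge cn^{1/4}$.

\medskip

For a tensor $A$ of order $d$ and a partition $\cJ=\{J_1,\ldots,J_l\}$ of $[d]=\{1,\ldots,d\}$, let $\|A\|_\cJ$ be the supremum of $\langle A,x_1\otimes\cdots\otimes x_l\rangle$ over unit vectors $x_i\in(\R^n)^{\otimes J_i}$. For $d=2$ these are the two norms in \eqref{eq:HW}.

\begin{theorem}\label{thm:poly}
Let $X$ be a random vector in $\R^n$ having the convex concentration property with constant $K$. Let $\varepsilon>0$ and $L=C_\varepsilon n^\varepsilon K$. Then for every polynomial $f$ of degree $D$ and all $p\ge2$,
\begin{equation}\label{eq:Latala}
\|f(X)-\E f(X)\|_p\le C_D\sum_{d=1}^D L^d\sum_{\cJ}p^{\#\cJ/2}\|\E\nabla^df(X)\|_\cJ ,
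\end{equation}
where $\cJ$ runs over the partitions of $[d]$. Consequently, for all $t>0$,
\[
\p(|f(X)-\E f(X)|\ge t)\le2\exp\Big(-\frac1{C_D}\min_{d,\cJ}\Big(\frac{t}{L^d\|\E\nabla^df(X)\|_\cJ}\Big)^{2/\#\cJ}\Big).
\]
\end{theorem}

\paragraph{\bf Remarks}

\paragraph{1.} For $X=G$ the inequality \eqref{eq:Latala} with $L=1$ can be reversed \cite{La,AW}. Thus the estimate is optimal up to the factor $n^\varepsilon$ in $L$.

\paragraph{2.} For $D=2$ one can take $L=CK$, by \cite{Ad}. Our last result shows that this is special to quadratic polynomials.

\begin{theorem}\label{thm:counter}
There is a universal constant $K$ such that for every $M>0$ each of the following holds for some $n$ and some random vector $X$ in $\R^n$ having the convex concentration property with constant $K$.
\begin{itemize}
\item[(a)] There is a cubic polynomial $f$ with $|\E\nabla^df(X)|\le1$ for $d=1,2,3$ and $\Var f(X)\ge M$.
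\item[(b)] $\E X=0$ and there is a set $\cA$ of matrices of operator norm at most $1$ such that $\E\sup_{A\in\cA}|(A+A^T)X|\le1$, while $Z=\sup_{A\in\cA}(X^TAX-\E X^TAX)$ satisfies $\E|Z-\E Z|\ge M$.
\end{itemize}
\end{theorem}

\paragraph{\bf Remarks}

\paragraph{1.} In the situation of (b), the uniform Hanson-Wright inequality of \cite{Ad} would bound $\E|Z-\E Z|$ by $C(K+K^2)$. So the concentration property assumed there cannot be weakened to the convex one.

\paragraph{2.} By (a), the factor $C_\varepsilon n^\varepsilon$ cannot be replaced by a constant in Theorem \ref{thm:poly}, nor therefore in Theorem \ref{thm:main}. We do not determine its true order of growth. In particular we do not know whether a power of $\log n$ suffices.

\section{Proofs of the main results}\label{sec:proofs}

The proof of Theorem \ref{thm:main} has three parts. First we approximate Gaussian chaoses by differences of smooth convex functions, at a logarithmic cost. Next we use these functions to compare two random vectors which satisfy the Poincar\'e inequality: if no convex function distinguishes them, then after smoothing no Lipschitz function does. Finally we find such vectors inside every set of not too small measure, and improve the trivial concentration bound in finitely many steps.

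\subsection{Notation and standard facts}

The letters $C,c$ denote positive constants whose values may change between occurrences. They may depend on the fixed parameters of the statement being proved, such as the order of a tensor, but never on the dimension. We assume that $n\ge2$, as we may by appending a zero coordinate.

Let $\gamma_\sigma$ be the law of $\sigma G$, $\gamma=\gamma_1$ and $P_\sigma f(x)=\E f(x+\sigma G)$. For functions on a Euclidean space, means and the norms $\|\cdot\|_p$ refer to $\gamma$. Bessel's inequality for the Hermite expansion of $\nabla f$ gives
\begin{equation}\label{eq:Bessel}
|\nabla^lP_\sigma f|\le\sqrt{(l-1)!}\,\sigma^{1-l}\,(P_\sigma|\nabla f|^2)^{1/2},\qquad l\ge1 .
\end{equation}
The Maurey-Pisier inequality \cite{Pi} states that for a mean zero, vector valued $C^1$ function $R$ and a convex function $\varphi$,
\begin{equation}\label{eq:Pisier}
\E\varphi(R(G))\le\E\varphi\Big(\frac\pi2\nabla R(G)G'\Big),
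\end{equation}
where $G'$ is an independent copy of $G$.

For a tensor $A$ of order $j$ and $\emptyset\ne I\subsetneq[j]$ we write $\|A\|_I=\|A\|_{\{I,I^c\}}$. This is the operator norm of $A$ seen as a matrix with row indices in $I$. We set $\|A\|=\max_I\|A\|_I$, and $\|A\|=0$ if $j=1$. For $A\in(\R^n)^{\otimes j}$, $j\ge2$, we have $\|A\|\le|A|\le\sqrt n\|A\|$.

Let $\Psi=(\Psi_i)_{i\le m}$ and $\Psi'=(\Psi'_i)_{i\le m}$ be tensors with a distinguished index $i$, whose remaining indices form disjoint nonempty sets $I$ and $I'$. Define
\[
\Psi(v)=\sum_iv_i\Psi_i\quad(v\in\R^m),\qquad \Psi\star\Psi'=\sum_i\Psi_i\otimes\Psi'_i .
\]
Then $|\Psi(v)|\le\|\Psi\||v|$. The inequality $\|\sum M_i\otimes N_i\|^2\le\|\sum M_iM_i^T\|\|\sum N_i^TN_i\|$ for matrices shows that for nonempty $J\subset I$ and $J'\subset I'$,
\begin{equation}\label{eq:star}
\|\Psi\star\Psi'\|_{J\cup(I'\setminus J')}\le\|\Psi\|_J\|\Psi'\|_{J'} .
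\end{equation}
Every nonempty proper subset of $I\cup I'$, or its complement, has this form, so $\|\Psi\star\Psi'\|\le\|\Psi\|\|\Psi'\|$. Finally, suppose that all dimensions are at most $n^C$. The tail bound for matrix Gaussian series \cite[Theorem 1.5]{Tr}, applied to each splitting of the indices, gives
\begin{equation}\label{eq:NCK}
\p(\|\Psi(G)\|> t\|\Psi\|)\le n^Ce^{-t^2/2},\qquad t>0.
\end{equation}

\subsection{Gaussian chaos and differences of convex functions}

Let $\cC(a,b)$ be the class of differentiable convex functions $g$ such that $|\nabla g|\le a$ and $\nabla g$ is $b$-Lipschitz. For $B\in(\R^n)^{\otimes j}$ let $f_B(x^1,\ldots,x^j)=\langle B,x^1\otimes\cdots\otimes x^j\rangle$. For a function $g$ on $(\R^n)^j$ let $\Pi g=\int g(x)\,x^1\otimes\cdots\otimes x^j\,d\gamma$. In this subsection constants depend only on $j$.

\begin{prop}\label{prop:dc}
Let $B\in(\R^n)^{\otimes j}$, $|B|\le a$, $\|B\|\le b$ and $\Lambda\ge3\log n$. There are $g,h\in\cC(\Lambda^Ca,\Lambda^Cb)$ such that $\|\nabla(g-h-f_B)\|_2\le a/\Lambda$.
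\end{prop}

The proof is by induction on $j$. The first lemma splits $B$ into contractions of tensors of lower order, and the second one treats a single contraction.

\begin{lemma}\label{le:split}
Let $j\ge2$, $B\in(\R^n)^{\otimes j}$ and let $M$ be a positive integer. Then $B$ is the sum of a tensor $B_0$ with $\|B_0\|\le C2^{-M}\|B\|$ and at most $CM$ tensors of the form $t\,\Psi\star\Psi'$, where $I\cup I'=[j]$ and
\[
\|\Psi\|,\|\Psi'\|\le C,\qquad 0<t\le C\|B\|,\qquad t\sqrt m\le|B|,\qquad m\le n^j .
\]
\end{lemma}

\begin{proof}
Let $D=5\cdot2^j$ and $w_I(A)=D^{-\#I}\|A\|_I$ for nonempty $I\subset[j-1]$. Then $w=\max_Iw_I$ is equivalent to $\|\cdot\|$. Fix $s>0$, $I$ and a tensor $A$ with $w(A)\le5s$. Let $A=\sum\lambda_iu_i\otimes u_i'$ be the singular value decomposition corresponding to $I$, and let $\lambda_1,\ldots,\lambda_m$ be the singular values exceeding $t=D^{\#I}s$. Thus $t\sqrt m\le|A|$. Lowering these values to $t$ amounts to subtracting $t\,\Psi\star\Psi'$, where $\Psi_i=u_i$ and $\Psi'_i=(\lambda_i/t-1)u'_i$.

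The tensor $\Psi$ is obtained from $A$ by applying an operator of norm at most $1/t$ to the indices in $I^c$. Similarly $\Psi'$ is obtained by applying such an operator to the indices in $I$. Hence $\|\Psi\|_J\le\|A\|_J/t$ for $J\subset I$ and $\|\Psi'\|_J\le\|A\|_J/t$ for $J\subset I^c$. In particular $\|\Psi\|,\|\Psi'\|\le C$.

After the subtraction $w_I\le s$. The new tensor is the image of $A$ under a contraction acting on the indices in $I$, and also under one acting on the indices in $I^c$. So $|A|$ does not increase, and neither does $w_J$ if $J\subset I$, $I\subset J$ or $I\cap J=\emptyset$. For the remaining sets $J$, \eqref{eq:star} applied to $J^c$ gives
\[
w_J(t\,\Psi\star\Psi')\le D^{-\#J}\,t^{-1}\|A\|_{I\setminus J}\|A\|_{J\setminus I}\le25sD^{-2\#(I\cap J)}\le2^{-j}s .
\]
Now start with $w\le4s$ and perform the operation once for each $I$. Then $w\le5s$ throughout and $w\le2s$ at the end. It remains to repeat this $M$ times, starting with $A=B$, $s=w(B)/4$ and halving $s$ each time.
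\end{proof}

\begin{lemma}\label{le:compose}
Assume that Proposition \ref{prop:dc} holds for all orders less than $j$. Let $B=\Psi\star\Psi'\in(\R^n)^{\otimes j}$, where $\|\Psi\|,\|\Psi'\|\le1$ and $m\le n^j$. For every $T\ge3\log n$ there is $g\in\cC(T^C\sqrt m,T^C)$ such that $|\Pi g-B|\le(3\log n)^C\sqrt m/T$.
\end{lemma}

\begin{proof}
Write the variables as $(x,y)\in(\R^n)^I\times(\R^n)^{I'}$. Let $\Theta(x)=(f_{\Psi_i}(x))_{i\le m}$ and $\Theta'(y)=(f_{\Psi'_i}(y))_{i\le m}$, so that $f_B=\langle\Theta,\Theta'\rangle$. We will use the identity $|u|^2/2=\max_v(\langle v,u\rangle-|v|^2/2)$, replacing the polynomials $\langle v,\Theta+\Theta'\rangle$ by convex functions. Every object defined below for $\Psi$ has a primed counterpart for $\Psi'$. Set $\eta=T^{-8}$ and $\beta=T^{-4}$. The letter $\ell$ stands for $(3\log n)^C$, with varying $C$.

\medskip
\emph{Step 1. A convex correction which does not depend on $v$.}
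Apply the assumption to $\Psi(\xi)$, $\xi\in\R^m$, with $\Lambda=T^9$. We get mean zero functions $u_\xi,\tilde u_\xi\in\cC\big(L_0(1+|\xi|),L_0(1+\|\Psi(\xi)\|)\big)$, where $L_0=T^C$, such that
\[
\|\nabla(u_\xi-\tilde u_\xi-\langle\xi,\Theta\rangle)\|_2\le CT^{-9}(1+|\xi|).
\]
By rounding $\xi$ to a fine lattice we make them measurable in $\xi$. Let $Q_\rho F(\xi)=\E F(\rho\xi+\sqrt{1-\rho^2}G)$ be the Ornstein-Uhlenbeck operator and take $\rho=T^{-9}/L_0$. Define $\hat g_\xi$ by applying $\rho^{-1}Q_\rho$, in the variable $\xi$, to the family of convex functions
\[
u_\xi+\tilde u_{-\xi}=\langle\xi,\Theta\rangle+(u_\xi-\tilde u_\xi-\langle\xi,\Theta\rangle)+(\tilde u_\xi+\tilde u_{-\xi}),
\]
and let $\hat g=\int\hat g_\xi\,d\gamma(\xi)$. On Hilbert space valued $L^2(\gamma)$, the operator $F\mapsto\rho^{-1}(Q_\rho F-\int Fd\gamma)$ is a contraction, fixes linear functions and has norm at most $\rho$ on even functions. Therefore
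\[
\int\|\nabla(\hat g_\xi-\hat g-\langle\xi,\Theta\rangle)\|_2^2\,d\gamma(\xi)\le CT^{-18}m .
\]
By Markov's inequality and \eqref{eq:NCK} there is a symmetric set $V_0$, $\gamma(V_0)\ge0.9$, on which the integrand is at most $CT^{-18}m$, $|\xi|\le C\sqrt m$, $\|\Psi(\xi)\|\le C\sqrt{\log n}$, and the same holds for $\Psi'$.

Let $\Omega=T\conv V_0$ and let $V\subset\Omega$ be an $\eta\sqrt m$-net of $\Omega$ with $\log\#V\le Cm\log T$. For $v\in V$ write $v/T$ as a convex combination $\sum t_i\xi_i$ of points of $V_0$ and put $g_v=T\sum t_i\hat g_{\xi_i}$. For other $v\in\Omega$ let $g_v$ be the function attached to a nearest point of $V$. Put $\bar g=T\hat g$. These functions have mean zero, and for some $L=T^C$, fixed from now on,
\begin{equation}\label{eq:common}
g_v,\bar g\in\cC(L\sqrt m,L),\qquad\|\nabla(g_v-\bar g-\langle v,\Theta\rangle)\|_2\le C\eta\sqrt m\qquad(v\in\Omega).
\end{equation}

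\medskip
\emph{Step 2. Independent copies.}
Let $N=\lceil L^2T^{17}\rceil$. Let $\bx=(x_1,\ldots,x_N)$ and $\by=(y_1,\ldots,y_N)$ be independent standard Gaussian vectors, and set
\[
U=\frac1{\sqrt N}\sum_{i=1}^N\Theta(x_i),\qquad\bar\Gamma=\frac1{\sqrt N}\sum_{i=1}^N\bar g(x_i),\qquad\Gamma_v=\frac1{\sqrt N}\sum_{i=1}^N(g_v-\bar g)(x_i).
\]
The function $R_v=\Gamma_v-\langle v,U\rangle$ satisfies $\|\nabla R_v\|_2\le C\eta\sqrt m$, and $\|\nabla\langle v,U\rangle\|_2\le\sqrt j|v|$. Moreover $\nabla\Gamma_v$ is $2L/\sqrt N$-Lipschitz, and there are at most $\#V$ distinct functions $\Gamma_v$. Gaussian concentration and the union bound thus give a function $e(\bx)\ge0$ with $\|e\|_4\le C\eta\sqrt m$ such that
\begin{equation}\label{eq:additive}
\Big|\sum_{i=1}^3t_i\nabla\Gamma_{v_i}(\bx)\Big|\le\sqrt j\,\Big|\sum_{i=1}^3t_iv_i\Big|+e(\bx)
\end{equation}
for all $v_i\in\Omega$ and $t_i\in\{0,\pm\beta,\pm1\}$.

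Each block of the matrix $\nabla\Theta(x)$ arises by contracting $\Psi$ with $\#I-1$ independent Gaussian vectors, and $\nabla U\nabla U^T$ is the average of the matrices $\nabla\Theta(x_i)\nabla\Theta(x_i)^T$. Iterating \eqref{eq:NCK} we get $\E\|\nabla U\|^8\le\ell$. The norm $\|\cdot\|_*$ with unit ball $\conv V_0$ satisfies $\E\|G\|_*^8\le C$, because $\gamma(V_0)\ge0.9$. So \eqref{eq:Pisier} and the comparison of Gaussian vectors with ordered covariances yield $\E\|U\|_*^8\le\ell$. In particular
\begin{equation}\label{eq:inside}
\E|U|^8\le\ell m^4,\qquad \p(U\notin\Omega/2)\le\ell T^{-8}.
\end{equation}

\medskip
\emph{Step 3. The errors are uniformly small.}
Let $\osc R=\max_{v\in V}R_v-\min_{v\in V}R_v$. We claim that
\begin{equation}\label{eq:osc}
\E\osc R\le\ell m/T^2 .
\end{equation}
We adapt the volume argument behind the dual Sudakov inequality (see \cite[Section 3.3]{LT}). Fix $\bx$ and write $D(v)=\nabla R_v(\bx)$ and $\delta^2=\int_\Omega|D|^2d\gamma$. Note that $\E\delta^2\le C\eta^2m$. The set $A=\{\xi\in\Omega/2\colon|D(\xi)|\le4\delta\}$ has Gaussian measure at least $0.8$. For $v\in V$, \eqref{eq:additive} shows that $|D-\beta D(v)|\le4\delta+e$ on $A+\beta v\subset\Omega$. By the Cauchy-Schwarz inequality,
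\[
\gamma(A+\beta v)\ge\gamma(A)^2\exp(-\beta^2|v|^2)\ge0.64\exp(-C\beta^2T^2m).
\]
Take a maximal subset of $D(V)$ with mutual distances greater than $r=2(4\delta+e)/\beta$, and let $N_0$ be its cardinality. The corresponding sets $A+\beta v$ are disjoint, so $N_0\le1.6\exp(C\beta^2T^2m)$. As $N_0$ is an integer, this gives $\log N_0\le C\beta^2T^2m$. Also $|D(v)|\le CT\sqrt m(1+\|\nabla U\|)+e$ by \eqref{eq:additive}. Hence
\[
\E_{G'}\max_{v\in V}\langle D(v),G'\rangle\le C\beta T\sqrt m\,\big(T\sqrt m(1+\|\nabla U\|)+e\big)+Cr\sqrt{m\log T}.
\]
The right-hand side has expectation at most $\ell m/T^2$. Thus \eqref{eq:osc} follows from \eqref{eq:Pisier}, applied to $(R_v)_{v\in V}$ and $(-R_v)_{v\in V}$.

\medskip
\emph{Step 4. The convex function.}
For $v\in V$ consider the following function of $z=(\bx,\by)$:
\begin{align*}
F_v&=\bar\Gamma+\Gamma_v+\bar\Gamma'+\Gamma'_v-\tfrac12|v|^2\\
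&=\bar\Gamma+\bar\Gamma'+\tfrac12|U+U'|^2-\tfrac12|v-U-U'|^2+R_v+R'_v .
\end{align*}
By \eqref{eq:common}, $F_v\in\cC(2L\sqrt m,L)$. Let $\lambda=\eta/L^2$ and let
\[
F(z)=\min_{\tilde z}\Big(\max_{v\in V}F_v(\tilde z)+\frac{|z-\tilde z|^2}{2\lambda}\Big)
\]
be the Moreau envelope of $\max_vF_v$. Then $F\in\cC(2L\sqrt m,1/\lambda)$. The vector $\nabla F(z)$ is a subgradient of $\max_vF_v$ at the minimizer $\tilde z$, and $|z-\tilde z|\le2\lambda L\sqrt m$. Consequently $\nabla F(z)$ lies within $2\eta\sqrt m$ of a convex combination of vectors $\nabla F_v(z)$, for which $F_v(z)\ge\max_{v'}F_{v'}(z)-8\eta m$.

Suppose that $U,U'\in\Omega/2$. Comparing any such $v$ with a point of $V$ nearest to $U+U'$, we get $|v-U-U'|^2\le C(\eta m+\osc R+\osc R')$. By \eqref{eq:additive},
\[
\big|\nabla\Gamma_v(\bx)-(\nabla\Gamma_u)(\bx)|_{u=U}-\nabla U^TU'\big|\le\sqrt j\,|v-U-U'|+e+\big|(\nabla R_u)(\bx)|_{u=U'}\big| .
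\]
Since $U'$ is independent of $\bx$, the last term has $L^2$ norm at most $C\eta\sqrt m$ on the event considered. Define
\[
W(\bx)=\nabla\bar\Gamma+\mathbf 1_{\{U\in\Omega/2\}}(\nabla\Gamma_u)(\bx)|_{u=U},\qquad \mathcal E=\nabla_{\bx}(F-\langle U,U'\rangle)-W .
\]
By the above and \eqref{eq:osc}, the event $\{U,U'\in\Omega/2\}$ contributes at most $\ell\sqrt m/T$ to $\|\mathcal E\|_2$. By \eqref{eq:additive} we always have $|\mathcal E|\le C(T\sqrt m+e)+\|\nabla U\||U'|$, so $\|\mathcal E\|_4\le\ell T\sqrt m$. By \eqref{eq:inside} and H\"older's inequality the complementary event also contributes at most $\ell\sqrt m/T$. Thus $\|\mathcal E\|_2\le\ell\sqrt m/T$.

Finally set $g(x,y)=N\,\E(F\mid x_1=x,\,y_1=y)$. This function belongs to $\cC(T^C\sqrt m,T^C)$. For a tensor $A$ with $|A|=1$ let $q=N^{-1}\sum_{i,k\le N}f_A(x_i,y_k)$, so that $\|q\|_2=1$. As $F$ is symmetric in the $x_i$ and in the $y_k$, we have $\E Fq=\langle\Pi g,A\rangle$. Also $\E\langle U,U'\rangle q=\langle B,A\rangle$. In the variable $\bx$, $q$ belongs to the Wiener chaos of order $\#I$, and $\E(\nabla_{\bx}q\mid\bx)=0$. Gaussian integration by parts gives
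\[
\langle\Pi g-B,A\rangle=\frac1{\#I}\,\E\langle\mathcal E,\nabla_{\bx}q\rangle\le\|\mathcal E\|_2 ,
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dc}]
For $j=1$ take $g=f_B$ and $h=0$. Let $j\ge2$. Apply Lemma \ref{le:split} with $M=\lceil C\Lambda\rceil$, so that $|B_0|\le a/(4j\Lambda)$. Apply Lemma \ref{le:compose} to each of the remaining terms, after normalization, with $T$ a sufficiently large power of $\Lambda$. Adding the resulting functions we get $g_0\in\cC(La,Lb)$, where $L=\Lambda^C$, with $|\Pi g_0-B|\le a/(2j\Lambda)$.

Let $\rho=1/(2L\Lambda)$. Let $g$ and $h$ be the sums of the functions $(2\rho)^{-j}Q_\rho g_0(\epsilon_1x^1,\ldots,\epsilon_jx^j)$ over the sequences of signs with product $1$ and $-1$ respectively. The Hermite expansion of $g-h$ contains only terms which are odd in every $x^i$. Those of degree $j$ add up to $f_{\Pi g_0}$ and the others have degree at least $j+2$. Hence
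\[
\|\nabla(g-h-f_B)\|_2\le\sqrt j\,|\Pi g_0-B|+\rho^2La\le a/\Lambda .\qedhere
\]
\end{proof}

\begin{cor}\label{cor:test}
Let $B\in(\R^n)^{\otimes j}$ be symmetric, $|B|=1$, and let $L=(3\log n)^C$. There are $g,h\in\cC(L,L\|B\|)$ on $\R^n$ such that for all $l\ge1$,
\[
\big|\nabla^lP_1(g-h)(0)-\mathbf 1_{\{l=j\}}B\big|\le C\sqrt{l!}/\log n .
\]
\end{cor}

\begin{proof}
Take the functions from Proposition \ref{prop:dc} with $\Lambda=3\log n$. Embed $\R^n$ isometrically by $\iota x=(x,\ldots,x)/\sqrt j$ and integrate out the orthogonal directions with respect to the Gaussian measure. This preserves the classes $\cC(a,b)$, and replaces $P_1(g-h)$ by its composition with $\iota$. Now $P_1f_B(\iota x)=j^{-j/2}\langle B,x^{\otimes j}\rangle$, and the error is controlled by \eqref{eq:Bessel}. It remains to multiply by $j^{j/2}/j!$.
\end{proof}

\subsection{Comparison of vectors satisfying the Poincar\'e inequality}

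We say that $Z$ satisfies ${\rm P}(s)$ if $\Var f(Z)\le s^2\E|\nabla f(Z)|^2$ for all smooth $f$ with bounded first and second derivatives. Then $Z$ has exponential tails and the inequality extends to smooth functions whose gradients grow polynomially. The constant $s$ is subadditive for independent sums. In this subsection the summands in sums of random vectors are independent. We write $W_1,W_2$ for the Wasserstein distances and set
\[
\dcx(U,U')=\sup\{|\E\varphi(U)-\E\varphi(U')|\colon\varphi\text{ convex and $1$-Lipschitz}\}.
\]

\begin{prop}\label{prop:pair}
For every $\alpha\in(0,1)$ there is $C$ such that if $n\ge C$ and random vectors $U,U'$ in $\R^n$ satisfy ${\rm P}(n^{-2\alpha})$, then
\[
W_1(U+n^\alpha G,\,U'+n^\alpha G)\le(\log n)^C\dcx(U,U')+1/n .
\]
\end{prop}

We will compare both sides with the differences of the cumulant tensors $\kappa_j$, defined by $\log\E e^{\langle\theta,Z\rangle}=\sum_j\langle\kappa_j(Z),\theta^{\otimes j}\rangle/j!$. Fix $k\ge2$ and write $\kappa(Z)=(\kappa_1(Z),\ldots,\kappa_k(Z))$. For a sequence $a=(a_1,\ldots,a_k)$ of symmetric tensors, $a_j$ of order $j$, let
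\[
|a|=\sum_j|a_j|,\qquad\|a\|=\max_j\|a_j\|,\qquad a(\nabla)F=\sum_j\frac1{j!}\langle a_j,\nabla^jF\rangle .
\]
The first two lemmas rely on classical properties of Appell polynomials. These polynomials also appear in \cite{GSS} and, together with cumulants, in the recent work on the KLS conjecture \cite{BK,BKL}.

\begin{lemma}\label{le:cumulants}
If $Z$ satisfies ${\rm P}(s)$, then $\|\kappa_j(Z)\|\le C_js^j$ for all $j\ge2$.
\end{lemma}

\begin{proof}
Let $M(\theta)=\E e^{\langle\theta,Z\rangle}$ and define symmetric tensors $A_l(x)$ by
\[
e^{\langle\theta,x\rangle}/M(\theta)=\sum_l\langle A_l(x),\theta^{\otimes l}\rangle/l! .
\]
Then $\E A_l(Z)=0$ for $l\ge1$ and $\partial_i\langle B,A_l\rangle=l\langle B_i,A_{l-1}\rangle$ for symmetric $B$. By induction $\E\langle B,A_l(Z)\rangle^2\le(l!s^l)^2|B|^2$. Thus the matrix $M_{l,l'}=\E A_l(Z)\otimes A_{l'}(Z)$ has operator norm at most $l!\,l'!\,s^{l+l'}$. Compare the terms of bidegree $(l,j-l)$ in
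\[
\log\frac{M(\theta+\theta')}{M(\theta)M(\theta')}=\log\Big(1+\sum_{l,l'\ge1}\frac{\langle M_{l,l'},\theta^{\otimes l}\otimes\theta'^{\otimes l'}\rangle}{l!\,l'!}\Big).
\]
We see that $\kappa_j$, as a matrix with $l$ row indices, is a fixed linear combination of tensor products of such matrices, of total order $j$, with rows and columns symmetrized.
\end{proof}

\begin{lemma}\label{le:step}
Let $Z,Z'$ satisfy ${\rm P}(s)$ and $W_2(Z,Z')\le1$. Let $\delta=\kappa(Z')-\kappa(Z)$ and assume that $|\delta|\le1$. If $F$ is smooth, $|\nabla^lF|\le1$ for $1\le l\le k$ and $|\nabla^{k+1}F|\le\tau$, then
\[
|\E F(Z')-\E F(Z)-\E\,\delta(\nabla)F(Z)|\le C_{k,s}(\tau+|\delta|^2).
\]
\end{lemma}

\begin{proof}
Solving a triangular system, choose a polynomial $q$ of degree at most $k$ such that $r=F-q$ satisfies $\E\nabla^lr(Z)=0$ for $0\le l\le k$. By the definition of cumulants $\E q(Z')=\E(e^{\delta(\nabla)}q)(Z)$, and this equals $\E F(Z)+\E\,\delta(\nabla)F(Z)+O(|\delta|^2)$. It remains to bound $\E r(Z')$.

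By the Poincar\'e inequality, $\|\nabla^lr(Z)\|_2\le C\tau$ for $0\le l\le k$. Couple $Z$ and $Z'$ optimally. With probability at least $1/2$ we have $|Z-Z'|\le2$ and $|\nabla^lr(Z)|\le C\tau$ for all $l\le k$. On this event Taylor's formula gives $|\nabla^lr(Z')|\le C\tau$ for all $l\le k$. Since
\[
\|\nabla^lr(Z')-\E\nabla^lr(Z')\|_2\le s\|\nabla^{l+1}r(Z')\|_2 ,
\]
we obtain $\|\nabla^lr(Z')\|_2\le C\tau$ successively for $l=k,\ldots,0$.
\end{proof}

The next lemma, a high-dimensional relative of the Cornish-Fisher expansion, provides vectors with prescribed small cumulants.

\begin{lemma}\label{le:realize}
Fix $k$ and $\alpha>0$, and let $n$ be large enough. There are random vectors $Y(a)$, defined for all $a$ with $a_1=0$ and $\|a\|\le n^{-\alpha}$, such that $Y(0)$ is standard Gaussian,
\begin{equation}\label{eq:family}
Y(a)\text{ satisfies }{\rm P}(C),\qquad W_2(Y(a),Y(a'))\le C|a-a'|,
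\end{equation}
and $|\kappa(Y(a))-\kappa(G)-a|\le Cn^{-6}$.
\end{lemma}

\begin{proof}
Let $\mathcal D(j,\alpha,r)$ be the convex set of symmetric tensors $A$ of order $j$ with $\|A\|\le n^{-\alpha}\log^rn$. Call $(j,\alpha,r)$ admissible if there are a constant $c\ge0$ and, for large $n$, vectors $Y(A)$, $A\in\mathcal D(j,\alpha,r)$, with the following properties. They satisfy \eqref{eq:family}, $Y(0)$ has the law of $\sqrt cG$, and the coefficients of each monomial of degree at most $k$ in the series
\[
\E e^{\langle\theta,Y(A)\rangle}\quad\text{and}\quad\exp\big(c|\theta|^2/2+\langle A,\theta^{\otimes j}\rangle\big)
\]
differ by at most $Cn^{-k-6}$. Triples with $j=1$ are admissible, with $Y(A)=A$. So are triples with $j\ge2$ and $\alpha>k+6$, with $Y(A)=0$, because the entries of $A$ are bounded by $\|A\|$. We will show that $(j,\alpha,r)$ is admissible whenever $(j-1,\alpha,r+1)$ and $(2j-2,2\alpha,2r)$ are. Then all triples are admissible, by induction on the number of doublings of $\alpha$ needed to exceed $k+6$ and, for fixed $\alpha$, on $j$.

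Let $Y_1,Y_2$ be the families for these two triples and let $\pi$ be the nearest point projection onto $\mathcal D(j-1,\alpha,r+1)$. Let $\tilde A$ be the symmetrization of $-\frac12A\star A$. By \eqref{eq:star} it belongs to $\mathcal D(2j-2,2\alpha,2r)$. Define
\[
Y(A)=\big(G+Y_1(\pi A(G))\big)+Y_2(\tilde A),
\]
where in the bracket $Y_1$ is sampled conditionally on $G$. By \eqref{eq:NCK}, $\pi A(G)=A(G)$ except with probability smaller than any power of $1/n$. The entries of $A(G)$ and $\pi A(G)$ have bounded moments. Hence the condition on coefficients follows from the identity of formal series
\[
\E\exp\big(\langle G,\theta\rangle+\langle A(G),\theta^{\otimes(j-1)}\rangle\big)=\exp\big(|\theta|^2/2+\langle A,\theta^{\otimes j}\rangle-\langle\tilde A,\theta^{\otimes(2j-2)}\rangle\big).
\]
The bound on $W_2$ follows from $\E|A(G)-A'(G)|^2=|A-A'|^2$ and $|\tilde A-\tilde A'|\le(\|A\|+\|A'\|)|A-A'|$.

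To check the Poincar\'e inequality, let $Z_\xi=\xi+Y_1(\pi A(\xi))$. As $|A(\xi)-A(\xi')|\le|\xi-\xi'|$, we have $W_2(Z_\xi,Z_{\xi'})\le C|\xi-\xi'|$. By Taylor's formula, the Lipschitz function $\phi(\xi)=\E f(Z_\xi)$ satisfies $|\nabla\phi(\xi)|^2\le C\E|\nabla f(Z_\xi)|^2$ almost everywhere. Thus
\[
\Var f(Z_G)=\E\Var(f(Z_G)\mid G)+\Var\phi(G)\le C\E|\nabla f(Z_G)|^2 ,
\]
and $(j,\alpha,r)$ is admissible.

Finally, let $Y_j$ and $c_j$ correspond to $(j,\alpha,1)$, and let $c=1+c_2+\dots+c_k$. Take
\[
Y(a)=c^{-1/2}\Big(G+\sum_{j=2}^kY_j(c^{j/2}a_j/j!)\Big).
\]
The entries of cumulants are fixed polynomials in the moments, so each of them is correct up to $Cn^{-k-6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
Since $|\E U-\E U'|\le\dcx(U,U')$, we may assume that $U,U'$ are centered. Let $\sigma=n^\alpha$ and $k=\lceil6/\alpha\rceil$. Set
\[
a=\kappa(U),\qquad a'=\kappa(U'),\qquad\Delta=a'-a,\qquad\omega=\max_{j\le k}\sigma^{1-j}|\Delta_j| .
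\]
By Lemma \ref{le:cumulants}, $\|a\|,\|a'\|\le Cn^{-2\alpha}$, and so $|a|,|a'|\le\sqrt n$.

Call $F$ regular if $F=P_{\sigma/2}f$ for a $1$-Lipschitz $f$. By \eqref{eq:Bessel}, such $F$ satisfies the assumptions of Lemma \ref{le:step} with $\tau=Cn^{-6}$, and
\begin{equation}\label{eq:omega}
|\Delta(\nabla)F|\le C\omega .
\end{equation}
For $t,t'\in[0,1]$ and $b\in\conv\{0,a,a',\Delta\}$ consider
\[
Z(t,t',b)=tU+t'U'+Y\big(b-\kappa(tU)-\kappa(t'U')\big).
\]
These vectors satisfy ${\rm P}(C)$ and have cumulants $\kappa(G)+b+O(n^{-6})$. Cut a segment in the space of parameters into at most $n^3$ steps, each being a fraction $n^{-3}$ of a segment in that space. Every step moves the law by at most $Cn^{-5/2}$ in $W_2$, and the cumulants by at most $Cn^{-5/2}$. Summing the estimates of Lemma \ref{le:step}, we obtain for regular $F$,
\begin{equation}\label{eq:same}
\E F(Z(t,t',b))=\E F(Y(b))+O(n^{-2}).
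\end{equation}
In the same way, for $b\in\{0,a\}$ and integers $0\le i\le n^3$,
\begin{equation}\label{eq:path}
\E F\Big(Y\Big(b+\frac{i\Delta}{n^3}\Big)\Big)-\E F(Y(b))=\frac1{n^3}\sum_{0\le l<i}\E\,\Delta(\nabla)F\Big(Y\Big(b+\frac{l\Delta}{n^3}\Big)\Big)+O(n^{-2}).
\end{equation}

Let $\sigma_1=\sqrt{\sigma^2-1}$. If $f$ is $1$-Lipschitz, then $P_{\sigma_1}f$ is regular. Since $Z(1,0,a)=U+G$ and $Z(0,1,a')=U'+G$ in law, \eqref{eq:omega}--\eqref{eq:path} give
\begin{equation}\label{eq:upper}
W_1(U+\sigma G,U'+\sigma G)\le C(\omega+n^{-2}).
\end{equation}
On the other hand $Z(1,0,0)=U+Y(-a)$ and $Z(0,1,\Delta)=U'+Y(-a)$. Adding the same independent vector does not increase $\dcx$. So by \eqref{eq:same}, for convex regular $F$,
\begin{equation}\label{eq:convex}
|\E F(Y(\Delta))-\E F(G)|\le\dcx(U,U')+Cn^{-2}.
\end{equation}

Assume that $\omega>0$ and that the maximum defining it is attained at $j$. Apply Corollary \ref{cor:test} to $B=\Delta_j/|\Delta_j|$, noting that $\|B\|\le Cn^{-2\alpha}/\omega$. Put $f(x)=\sigma(g-h)(x/\sigma)$ and $F=P_{\sigma_1}f$. Then $F/L$ is a difference of two convex regular functions, and for large $n$,
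\[
\E\,\Delta(\nabla)F(G)=\sum_{l\le k}\frac{\sigma^{1-l}}{l!}\langle\Delta_l,\nabla^lP_1(g-h)(0)\rangle\ge\frac{\omega}{2k!}.
\]
Write $\Delta(\nabla)F=P_{\sigma/2}\,\Delta(\nabla)P_{\sigma_2}f$, where $\sigma_2\ge\sigma/2$. The directional derivatives of $f$ are Lipschitz with constant $CLn^{-2\alpha}/\omega$. Applying \eqref{eq:omega} to their images under $P_{\sigma_2}$, we see that $\Delta(\nabla)P_{\sigma_2}f$ is $CLn^{-2\alpha}$-Lipschitz. Thus $\Delta(\nabla)F$ is $CLn^{-2\alpha}$ times a regular function. By \eqref{eq:omega} and \eqref{eq:path} applied to that function,
\[
\E\,\Delta(\nabla)F(Y(i\Delta/n^3))\ge\frac\omega{2k!}-CLn^{-2\alpha}(\omega+n^{-2})\ge\frac{\omega}{4k!}-n^{-2}
\]
for all $i\le n^3$. Now \eqref{eq:path} and \eqref{eq:convex}, applied to the two convex parts of $F/L$, give $\omega\le CL(\dcx(U,U')+n^{-2})$. Together with \eqref{eq:upper} this proves the proposition.
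\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:poly}}

Let $H(\cdot|\cdot)$ denote the relative entropy. We will use the variational formula $H(\mu_1|\mu)=\sup_f(\int fd\mu_1-\log\int e^fd\mu)$. It implies that if $\mu(|f|>b+s\sqrt h)\le4e^{-h}$ for all $h\ge1$, then
\begin{equation}\label{eq:entropy}
\int f^2d\mu_1\le C\big(b^2+s^2+s^2H(\mu_1|\mu)\big).
\end{equation}
We say that $X$ satisfies ${\rm C}(\sigma,b)$ if for every $1$-Lipschitz $f$ there is $m_f\in\R$ such that
\[
\p\big(|f(X+\sigma G)-m_f|>b+3\sigma\sqrt h\big)\le4e^{-h},\qquad h\ge1 .
\]
The next lemma reduces the defect $b$ at a small cost in $\sigma$. Its first step uses the log-Harnack inequality (see \cite{Wa}). Its second step uses the link between strong data processing and the Poincar\'e inequality (see \cite{KO}).

\begin{lemma}\label{le:bootstrap}
For every $\alpha\in(0,1)$ there is $C$ with the following property. Let $n\ge C$ and let $X$ be a bounded random vector in $\R^n$ having the convex concentration property with constant $1$. If $X$ satisfies ${\rm C}(\sigma,b)$ with $\sigma\ge1$, then it satisfies ${\rm C}(\sigma',b')$, where $b'=(\log n)^Cb/\sigma$ and the ratio $\sigma'/\sigma\in[1,Cn^{3\alpha}]$ depends only on $n$ and $\alpha$.
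\end{lemma}

\begin{proof}
Let $\mu$ be the law of $X$ and $p=1+b^2/\sigma^2$.

\medskip
\emph{Step 1.} We show that for $s=C_0\sigma$, with $C_0$ universal, and all probability measures $\mu_1$,
\begin{equation}\label{eq:SDPI}
H(\mu_1*\gamma_s|\mu*\gamma_s)\le\tfrac14H(\mu_1|\mu)+p .
\end{equation}
Let $\nu=\mu*\gamma_\sigma$, $\nu_1=\mu_1*\gamma_\sigma$ and $\tau^2=s^2-\sigma^2$. Take a bounded $f$ with $\int P_\tau e^fd\nu=1$. The set $D=\{P_\tau e^f\le2\}$ has $\nu(D)\ge1/2$. The variational formula for two Gaussian measures gives $P_\tau f(z)\le\log P_\tau e^f(z')+|z-z'|^2/(2\tau^2)$, so
\[
P_\tau f\le\log2+\frac{\dist(\cdot,D)^2}{2\tau^2}.
\]
The $1$-Lipschitz function $\dist(\cdot,D)$ vanishes with $\nu$-probability at least $1/2$, so its centering constant in ${\rm C}(\sigma,b)$ is at most $b+6\sigma$ in absolute value. By \eqref{eq:entropy} and $H(\nu_1|\nu)\le H(\mu_1|\mu)$,
\[
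\int P_\tau f\,d\nu_1\le\log2+\frac{C}{\tau^2}\big(b^2+\sigma^2+\sigma^2H(\mu_1|\mu)\big).
\]
Taking the supremum over $f$ and $C_0$ large enough, we get \eqref{eq:SDPI}.

\medskip
\emph{Step 2.} Let $E$ be a closed set with $\mu(E)\ge e^{-h}$. We construct a probability measure $\mu_E$ on $E$ such that $H(\mu_E|\mu)\le4p+2h$ and $\mu_E*\gamma_s$ satisfies ${\rm P}(2s)$. Consider
\[
J(\mu_1)=H(\mu_1*\gamma_s|\mu*\gamma_s)-\tfrac12H(\mu_1|\mu)
\]
on the probability measures on the compact set $E\cap\operatorname{supp}\mu$. The first term is weakly continuous by dominated convergence, and relative entropy is lower semicontinuous. So $J$ has a maximizer $\mu_E$. Comparing with $\mu(\cdot|E)$ and using \eqref{eq:SDPI}, we get $-h/2\le J(\mu_E)\le p-\frac14H(\mu_E|\mu)$. This is the entropy bound.

Let $X_E$ have law $\mu_E$ and let $Y_E=X_E+sG$. For a bounded $u$ with $\E u(X_E)=0$, the second derivative of $t\mapsto J((1+tu)\mu_E)$ at zero is nonpositive, that is
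\[
\E\big(\E(u(X_E)\mid Y_E)\big)^2\le\tfrac12\E u(X_E)^2 .
\]
Passing to the adjoint operator, $\Var\E(f(Y_E)\mid X_E)\le\frac12\Var f(Y_E)$. By the Gaussian Poincar\'e inequality,
\[
\Var f(Y_E)\le2\,\E\Var(f(Y_E)\mid X_E)\le2s^2\E|\nabla f(Y_E)|^2 .
\]

\medskip
\emph{Step 3.} Let $h\ge1$ and let $E,E'$ be closed sets of measure at least $e^{-h}$. By the convex concentration property and \eqref{eq:entropy},
\[
\dcx(Y_E,Y_{E'})\le\dcx(X_E,X_{E'})\le C\sqrt{p+h}.
\]
Apply Proposition \ref{prop:pair} to $Y_E$ and $Y_{E'}$ divided by $2sn^{2\alpha}$. With $\sigma'=s\sqrt{1+4n^{6\alpha}}$ we obtain, for large $n$,
\[
W_1(X_E+\sigma'G,X_{E'}+\sigma'G)\le(\log n)^C\big(b/\sigma+\sqrt h\big)+\sigma'/n\le b'+\sigma'\sqrt h .
\]
Let $f$ be $1$-Lipschitz, $F=P_{\sigma'}f$, and let $m_f$ be a median of $F(X)$. For $E=\{F\ge m_f+r\}$ and $E'=\{F\le m_f\}$ the left-hand side would be at least $r$. Hence $\mu(E)<e^{-h}$ whenever $r>b'+\sigma'\sqrt h$. The lower tail is treated in the same way. Finally, by Gaussian concentration, $|f(X+\sigma'G)-F(X)|\le\sigma'\sqrt{2h}$ except with probability $2e^{-h}$.
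\end{proof}

\begin{lemma}\label{le:iso}
If $Z$ has the concentration property with constant $s$ and $\tau\ge Cs$, then the law $\nu$ of $Z+\tau G$ satisfies $\nu^+(A)\ge c\,\mathcal I(\nu(A))/\tau$ for all Borel sets $A$.
\end{lemma}

\begin{proof}
Let $u=\nu(A)\in(0,1)$. By the Neyman-Pearson lemma, the function $\psi=\Phi^{-1}(P_\tau\mathbf 1_A)$ is $1/\tau$-Lipschitz. Let $\zeta=\psi(Z)$, so that $u=\E\Phi(\zeta)$. The Gaussian isoperimetric inequality gives $\nu(A_r)\ge\E\Phi(\zeta+r/\tau)$, whence $\nu^+(A)\ge\E\Phi'(\zeta)/\tau$. It remains to prove that $\E\Phi'(\zeta)\ge c\,\mathcal I(u)$. Replacing $\zeta$ by $-\zeta$ if necessary, we may assume that $u\le1/2$.

Let $a=-\E\zeta$. We have $\p(|\zeta+a|\ge t)\le2\exp(-t^2\tau^2/s^2)$, where $\tau/s$ is large. In particular $a\ge-2$, and if $|a|\le2$, then $\E\Phi'(\zeta)\ge c$. If $a>2$, then $u\ge\Phi(-2a)/2$. This implies both $\p(\zeta>-a/2)\le u/2$ and $\mathcal I(u)\le Cu\sqrt{\log(1/u)}\le Cau$. Since $\Phi'(t)\ge|t|\Phi(t)$ for $t<0$, we get
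\[
\E\Phi'(\zeta)\ge\frac a2\,\E\Phi(\zeta)\mathbf 1_{\{\zeta\le-a/2\}}\ge\frac{au}4\ge c\,\mathcal I(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varepsilon\in(0,1)$. Suppose first that $X$ is bounded and $K=1$. Linear functions and norms are convex, so $\E|X-\E X|^2\le2n$ and $\p(|X-\E X|>\sqrt{2n}+\sqrt h)\le2e^{-h}$. Together with Gaussian concentration this shows that $X$ satisfies ${\rm C}(n^\varepsilon,\sqrt{2n})$.

Apply Lemma \ref{le:bootstrap} repeatedly, with $\alpha=\varepsilon^2/20$. For large $n$ each application multiplies $b$ by at most $n^{-\varepsilon/2}$. After $\lceil2/\varepsilon\rceil$ steps we arrive at ${\rm C}(\sigma_0,1)$, where $\sigma_0\in[1,n^{2\varepsilon}]$ depends only on $n$ and $\varepsilon$. Thus $X+\sigma_0G$ has the concentration property with constant $C\sigma_0$, where $C$ is universal. For the finitely many remaining $n$ the same holds with $\sigma_0=\sqrt n$, by the initial estimate.

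If $X$ is unbounded, condition it on a ball of probability at least $1/2$. This changes the convex concentration constant by at most a universal factor, and the conclusion passes to the limit as the radius tends to infinity. So in general $X+\sigma_0G$ has the concentration property with constant $C\sigma_0$ for some $\sigma_0\le C_\varepsilon n^{2\varepsilon}K$. Lemma \ref{le:iso} now gives \eqref{eq:iso} for all $\sigma\ge C\sigma_0$. It is classical that \eqref{eq:iso} implies the logarithmic Sobolev inequality, which in turn implies concentration \cite{BM,Le}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $Y=X+LG$. By Theorem \ref{thm:main}, $Y$ satisfies the logarithmic Sobolev inequality with constant $CL^2$. By \cite[Theorem 1.2]{AW}, combined as explained there with \cite{AS}, every such vector satisfies \eqref{eq:Latala} for all polynomials.

The operator $P_L$ is invertible on polynomials of degree at most $D$. Let $\tilde f=P_L^{-1}f$. Then $f(X)=\E(\tilde f(Y)\mid X)$ and $\E\nabla^d\tilde f(Y)=\E\nabla^df(X)$ for all $d$. By Jensen's inequality $\|f(X)-\E f(X)\|_p\le\|\tilde f(Y)-\E\tilde f(Y)\|_p$, which gives \eqref{eq:Latala}. The tail bound follows from Chebyshev's inequality in $L^p$.
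\end{proof}

\section{Counterexamples. Cubic polynomials and suprema of quadratic forms}\label{sec:counter}

For a function $f$ on a Euclidean space let $\dc(f)$ be the infimum of $\max_i\|\nabla g_i\|_2$ over all representations $f=g_1-g_2$ with $g_1,g_2$ convex. We first exhibit functions for which $\dc(f)$ is much larger than $\|\nabla f\|_2$, and then turn them into measures by duality. The obstruction is related to the rigidity of convex noncommutative polynomials, found by Helton and McCullough \cite{HM}.

Consider the Euclidean space of pairs $z=(x,W)$, where $x\in\R^m$ and $W$ is a symmetric $m\times m$ matrix, with $|z|^2=|x|^2+|W|^2$. Let
\[
f^{(1)}_m(z)=\frac{\langle x,Wx\rangle-\tr W}{m},\qquad f^{(2)}_m(z)=\frac{|Wx|}{\sqrt m}.
\]
We will use L\"owner's theorem \cite{Do} in the following form. If $\psi$ is a smooth real function on an interval and the kernel $(\psi(s)-\psi(t))/(s-t)$ is positive semidefinite, then $\psi$ continues analytically to the upper half-plane, with nonnegative imaginary part. In particular $|\psi(ir)|=O(r)$ as $r\to\infty$.

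\begin{lemma}\label{le:Loewner}
The sequences $\dc(f^{(1)}_m)$ and $\dc(f^{(2)}_m)$ are unbounded.
\end{lemma}

\begin{proof}
Suppose that one of the sequences $f_m$ has representations $f_m=g_1-g_2$ with $\|\nabla g_i\|_2\le M$. By averaging we may assume that $g_1,g_2$, like $f_m$, are invariant under the maps $(x,W)\mapsto(Ox,OWO^T)$, where $O$ is orthogonal. Write $\xi=x/\sqrt m$ and $S=W/\sqrt m$, and let $\varsigma$ be the semicircle law on $[-\sqrt2,\sqrt2]$. By Markov's inequality and Wigner's theorem we can choose points $z=z_m$ at which $g_1,g_2$ are differentiable, $|\nabla g_i|\le3M$, $\|S\|\le C$ and, as $m\to\infty$,
\[
\tfrac1m\tr S\to0,\qquad\langle\xi,S^l\xi\rangle\to\int s^ld\varsigma\quad(l\ge0).
\]
Let $g$ be one of $g_1,g_2$, let $\nabla g(z)=(y,Y)$ and $A=\xi y^T+2SY$. Differentiating along rotations, we get $\tr(JA)=0$ for all antisymmetric $J$, so $A$ is symmetric. Let $z'$ be the image of $z$ under the reflection in the hyperplane orthogonal to a vector $v\neq0$. By convexity and invariance, $\langle\nabla g(z),z-z'\rangle\ge0$, which reads
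\begin{equation}\label{eq:reflection}
\langle v,Av\rangle\ge2\langle v,Sv\rangle\langle v,Yv\rangle/|v|^2 .
\end{equation}
Fix a polynomial $p$ and take $v=p(S)\xi+Rw$, where $w$ is a uniformly distributed unit vector. The quantities $Yw$, $Aw$, $\langle w,Sw\rangle$, $\langle w,p(S)\xi\rangle$ and $\langle w,Sp(S)\xi\rangle$ tend to zero in probability. Letting $m\to\infty$ and then $R\to\infty$ in \eqref{eq:reflection}, we obtain $\liminf_m\langle p(S)\xi,Ap(S)\xi\rangle\ge0$.

Since $|y|,|Y|\le3M$, along a subsequence we have, for all polynomials $p,q$,
\[
\langle y,p(S)\xi\rangle\to\int\bar y\,p\,d\varsigma,\qquad\langle p(S)\xi,Yq(S)\xi\rangle\to\iint\bar Y(s,t)p(s)q(t)\,d\varsigma(s)d\varsigma(t),
\]
where $\bar y\in L^2(\varsigma)$ and $\bar Y\in L^2(\varsigma\otimes\varsigma)$ is symmetric. Thus the kernel $\bar A(s,t)=\bar y(t)+2s\bar Y(s,t)$ is symmetric and positive semidefinite. Its symmetry means that $2\bar Y(s,t)=(\bar y(s)-\bar y(t))/(s-t)$, and therefore
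\[
\bar A(s,t)=\frac{\psi(s)-\psi(t)}{s-t},\qquad\text{where }\psi(s)=s\bar y(s).
\]
Convolving $\psi$ with a smooth probability density of small support averages diagonal translates of this kernel. So L\"owner's theorem applies to the convolution on $(-1,1)$.

Let $\psi_1,\psi_2$ correspond to $g_1,g_2$, along a common subsequence. We have $\nabla_xf^{(1)}_m=2S\xi$ and $\nabla_xf^{(2)}_m=S^2\xi/|S\xi|$. Hence $\psi_1-\psi_2$ is a polynomial of degree two or three, and it remains so after the convolution. This contradicts the bound $O(r)$ on the imaginary axis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
It suffices to obtain the upper bounds with a universal constant in place of $1$. Let $f$ be $f^{(1)}_m$ or $f^{(2)}_m$, with $m$ such that $\dc(f)>M$.

The mean zero convex functions with $\|\nabla g\|_2\le M$ form a compact subset of $L^2(\gamma)$. So the set of differences $g_1-g_2$ of convex functions with $\|\nabla g_i\|_2\le M$ is closed in $L^1(\gamma)$. It is convex and symmetric, contains the constants and does not contain $f$. By the Hahn-Banach theorem there is a bounded function $u$ such that
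\begin{equation}\label{eq:dual}
\int u\,d\gamma=0,\qquad\int fu\,d\gamma=M,\qquad\Big|\int\varphi u\,d\gamma\Big|\le\|\nabla\varphi\|_2
\end{equation}
for all convex $\varphi$ with $\|\nabla\varphi\|_2<\infty$. As $f^{(2)}_m$ is even, in that case we may replace $u$ by its even part.

For $N\ge4\|u\|_\infty^2$ and $t\in[0,1]$ let $\mu_t=((1+tu/\sqrt N)\gamma)^{\otimes N}$. The factors have densities between $1/2$ and $3/2$ with respect to $\gamma$. By the Holley-Stroock perturbation principle and tensorization (see \cite{Le}), $\mu_t$ satisfies the logarithmic Sobolev inequality with a universal constant. Hence it has the concentration property with a universal constant. For a convex $1$-Lipschitz $\varphi$, applying \eqref{eq:dual} in each variable $z_i$ gives
\[
\Big|\frac d{dt}\int\varphi\,d\mu_t\Big|\le\frac1{\sqrt N}\sum_{i=1}^N\Big(2\int|\nabla_{z_i}\varphi|^2d\mu_t\Big)^{1/2}\le\sqrt2 .
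\]
Therefore a vector $X$ with law $(\mu_0+\mu_1)/2$ has the convex concentration property with a universal constant. On the other hand, the means of $F=N^{-1/2}\sum_{i\le N}f(z_i)$ under $\mu_0$ and $\mu_1$ differ by $M$. Thus
\begin{equation}\label{eq:gap}
\E|F(X)-a|\ge M/2\quad\text{for all }a\in\R .
\end{equation}

(a) Let $f=f^{(1)}_m$. This function belongs to the third Wiener chaos and $\|f\|_2^2\le2$. As $N\to\infty$, $|\E\nabla^dF(X)|\to|\int\nabla^df\,d\gamma|\le C$ for $d=1,2,3$, while $\Var F(X)\ge M^2/4$ by \eqref{eq:gap}.

(b) Let $f=f^{(2)}_m$. Then $X$ is symmetric. We have $f=\sup_{|v|\le1}q_v$, where $q_v(z)=\langle v,Wx\rangle/\sqrt m$. Let $\cA$ consist of the symmetric matrices of the quadratic forms $N^{-1/2}\sum_iq_{v_i}(z_i)$, $|v_i|\le1$. Their operator norms are at most $1$, and $\sup_{A\in\cA}X^TAX=F(X)$. The function $\sup_v|\nabla q_v|^2\le(\|W\|^2+|x|^2)/m$ has Gaussian mean at most $C$, so $\E\sup_{A\in\cA}|(A+A^T)X|\le C$.

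Each $q_v$ has Gaussian mean zero. It is also a difference of two convex quadratic forms whose gradients are dominated by $|\nabla q_v|$. By \eqref{eq:dual},
\[
|\E X^TAX|=\frac1{2N}\Big|\sum_{i=1}^N\int q_{v_i}u\,d\gamma\Big|\le C\qquad(A\in\cA).
\]
Hence $|Z-F(X)|\le C$, and \eqref{eq:gap} gives $\E|Z-\E Z|\ge M/2-C$. Since $M$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
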